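\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Width and linear extensions of random orders]
{Asymptotics for the width and for the number of linear extensions of random orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the width of a random $d$-dimensional order, its number of linear
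extensions, and its probability of being an antichain all converge after
normalization, for every $d\ge2$. We find the three limit shapes, which are Gaussian,
and the asymptotics of the three constants as $d\to\infty$. The proofs rest on
variational principles for height functions on a Poisson process.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{random $d$-dimensional order}, introduced by Winkler~\cite{Win}, is the
intersection of $d$ independent uniformly random linear orders on $n$ elements. For
$d=2$ its chains and antichains are the monotone subsequences of a random
permutation, and a great deal is known about them. For general $d$ there is a law of
large numbers for the height, while other basic parameters have been determined only
up to constants. In this paper we obtain the missing limit theorems for three of them.

\subsection{Main results}
Fix $d\ge2$. We realize the random order as a set $P_n$ of $n$ independent uniform
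points in $[0,1]^d$, compared coordinatewise. For a finite poset $P$, let $W(P)$ be
its \emph{width}, the largest size of an antichain, and let $L(P)$ be its number of
\emph{linear extensions}. Let $q_d(n)$ be the probability that $P_n$ is an antichain.

The height of $P_n$ is asymptotic to a constant times $n^{1/d}$. This was proved by
Bollob\'as and Winkler~\cite{BW}, extending Hammersley's theorem for $d=2$, where the
constant is~$2$ by the work of Logan--Shepp and Vershik--Kerov (see~\cite{Rom}). For
the width and for linear extensions, Brightwell~\cite{Bri} showed in 1992 that with
high probability
\begin{equation}\label{eq:Bri}
\tfrac12\sqrt d-C\,\le\,\frac{W(P_n)}{n^{1-1/d}}\,\le\,4d,
\qquad\quad
\ee^{-2}\,\le\,\frac{L(P_n)^{1/n}}{n^{1-1/d}}\,\le\,2d,
\end{equation}
and that the same bounds hold for the expectations. Points in dimension $d+1$ form an
antichain exactly when listing them by decreasing last coordinate gives a linear
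extension of the order defined by the other coordinates. Hence
\begin{equation}\label{eq:mean}
\E\, L(P_n)\,=\,n!\;q_{d+1}(n),
\end{equation}
and Brightwell's bounds determine $q_d(n)$ up to a factor exponential in~$n$.

These bounds raise the question of whether the normalized quantities converge. In the
plane, the width has the same law as the height, and $q_2(n)=1/n!$. As far as we
know, the question has remained open in all other cases, including that of linear
extensions for $d=2$. We answer it in every dimension.

\begin{theorem}\label{thm:limits}
For every $d\ge2$ there are constants $\omega_d,\lambda_d,\alpha_d\in(0,\infty)$ such
that, as $n\to\infty$,
\[
\frac{W(P_n)}{n^{1-1/d}}\to\omega_d,\qquad
\frac{L(P_n)^{1/n}}{n^{1-1/d}}\to\lambda_d,\qquad
n^{1/(d-1)}\,q_d(n)^{1/n}\to\alpha_d ,
\]
where the first two limits are in probability.
\end{theorem}

The subadditivity argument for the height works because a longest chain follows a
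straight line. Our next result shows that here the optimal shapes are curved in
general. Let $\Phi$ be the standard normal distribution function, and put
\begin{equation}\label{eq:hstar}
h^*(x)\,:=\,\Phi\Bigl(\frac{\Phi^{-1}(x_1)+\dots+\Phi^{-1}(x_d)}{\sqrt d}\Bigr),
\qquad x\in(0,1)^d .
\end{equation}
Let $\mu_d$ be the law of $(\Phi(G_1),\dots,\Phi(G_d))$, where the $G_i$ are jointly
Gaussian with mean~$0$, variance~$1$ and pairwise correlation $-1/(d-1)$. This measure
lives on the hypersurface $\{h^*=\frac12\}$.

\begin{theorem}\label{thm:shapes}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] For every $\delta>0$ there is $c>0$ such that, with probability tending
to~$1$, all but a fraction $\ee^{-cn}$ of the linear extensions
$T:P_n\to\{1,\dots,n\}$ satisfy
\[
|T(x)/n-h^*(x)|\le\delta\qquad\text{for all } x\in P_n\cap[\delta,1-\delta]^d .
\]
\item[(b)] For any choice of a largest antichain of $P_n$, the uniform probability
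measure on it converges weakly to $\mu_d$, in probability.
\item[(c)] Conditioned on $P_n$ being an antichain, the uniform probability measure on
$P_n$ converges weakly to $\mu_d$, in probability.
\end{enumerate}
\end{theorem}

Our approach comes from the work of Morales, Pak and Tassy~\cite{MPT}, who proved the
corresponding limit theorem for linear extensions of skew Young diagrams. Their idea
is to remove the superexponential factor, to write what remains as a partition function
of height functions with position-dependent weights, and to extend to it the
variational principle of Cohn, Kenyon and Propp~\cite{CKP}. We follow this plan,
including the use of an extension lemma and the truncation of a logarithmic singularity.

Two inputs of~\cite{MPT} have no analogue for random orders: the hook formula, and the
exact solution of the local model. In place of the first we use the order polytope, as
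Sun~\cite{Sun} did for tableaux. In place of the second we use the invariance of the
Poisson process under diagonal maps of determinant one, which determines each surface
tension up to a single constant. The resulting variational problems can be solved
exactly once the points are given Gaussian coordinates. The constants of
Theorem~\ref{thm:limits} are expressed through the local constants
in~\eqref{eq:omega}, \eqref{eq:alpha} and~\eqref{eq:lambda}. We do not have closed
formulas for them.

\subsection{Weak Bruhat order}
For $\pi,\pi'\in S_n$, write $\pi\le\pi'$ if every pair of positions inverted by $\pi$
is inverted by~$\pi'$. Hammett and Pittel~\cite{HP} studied how often two random
permutations are related in this way. The relation $\pi\le\pi'$ says that the points
$(i,-\pi(i),\pi'(i))$ form an antichain in~$\R^3$. Thus
Theorems~\ref{thm:limits} and~\ref{thm:shapes} specialize as follows.

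\begin{corollary}\label{cor:weak}
Two independent uniform permutations in $S_n$ satisfy $\pi\le\pi'$ with probability
$n^{-n/2}(\alpha_3+o(1))^n$. Conditioned on this event, $\pi$ and $\pi'$ converge in
probability, as permutons, to the Gaussian copulas with correlations $\frac12$ and
$-\frac12$. With high probability, a uniform permutation has
$n^{n/2}(\lambda_2+o(1))^n$ permutations above it.
\end{corollary}

\subsection{High dimension}
The upper and lower bounds in~\eqref{eq:Bri} differ by factors of order $\sqrt d$
and~$d$. We close both gaps.

\begin{theorem}\label{thm:high}
As $d\to\infty$, we have \ $\omega_d\sim\alpha_d\sim\sqrt{d/\ee}$ \ and \
$\lambda_d\sim\sqrt d/\ee^2$.
\end{theorem}

\subsection{Structure of the paper}
Section~\ref{s:back} contains notation and a priori bounds. The two variational
principles are stated in Section~\ref{s:vp}. In Section~\ref{s:apply} we solve the
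variational problems and obtain Theorems~\ref{thm:limits} and~\ref{thm:shapes}. The
principles themselves are proved in Section~\ref{s:proof}, and Theorem~\ref{thm:high}
in Section~\ref{s:high}. Section~\ref{s:fin} discusses related work and open problems.

\section{Background and notation}\label{s:back}

\subsection{Conventions}
Throughout, $m:=d-1$ and $\beta:=m/d$. We write
\[
\one:=(1,\dots,1),\qquad \ell(x):=x_1+\dots+x_d,\qquad
\sigma(p):=(p_1\cdots p_d)^{1/d}\quad\text{for }p\ge0 .
\]
A function $f$ on a subset of $\R^d$ is \emph{monotone} if $x\le x'$ implies
$f(x)\le f(x')$. A \emph{box} is a product of bounded open intervals. Two sets are
\emph{incomparable} if no point of one is comparable or equal to a point of the other.
We write $|\cdot|$ for both volume and cardinality, and ``whp'' for ``with probability
tending to~$1$''. The standard Gaussian densities on $\R$ and $\R^d$ are $\varphi$
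and~$\gamma$. Constants $C$ may depend on~$d$.

Let $\Pi_\rho$ be the Poisson process on $\R^d$ with intensity function $\rho$, and
let $\Pi:=\Pi_1$. We use the Mecke formula and the Poincar\'e inequality
\[
\Var f(\Pi_\rho)\,\le\,\E\int\bigl(f(\Pi_\rho\cup\{x\})-f(\Pi_\rho)\bigr)^2\rho(x)\,dx ,
\]
see~\cite[Ch.~4 and~18]{LP}. If $A(P)$ denotes the number of antichains of $P$,
including the empty one, then the Mecke formula gives
\begin{equation}\label{eq:EA}
\E A(\Pi_\rho)\,=\,\sum_{k\ge0}\frac1{k!}
\int_{\{x^1,\dots,x^k\}\text{ antichain}}\rho(x^1)\cdots\rho(x^k)\,dx^1\cdots dx^k .
\end{equation}

\subsection{Antichains and height functions}
Let $\cH:=\{y\in\R^d:\ell(y)=0\}$, with coordinates $y_1,\dots,y_m$ and measure
$dy=dy_1\cdots dy_m$. A \emph{cube} in $\cH$ is an open axis-parallel cube in these
coordinates. Every $x\in\R^d$ is uniquely of the form
\[
x=[y,z]:=y+\tfrac zd\,\one,\qquad y\in\cH,\quad z=\ell(x),
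\]
and $dx=dy\,dz$. We say that $x$ lies \emph{over}~$y$. For $v\in\cH$ put
$\|v\|:=d\max_i(-v_i)$. This is an asymmetric norm, and $[y,z]\le[y',z']$ if and only
if $z'-z\ge\|y'-y\|$.

A \emph{height function} is a map $u:\cH\to\R$ with $u(y')-u(y)\le\|y'-y\|$ for all
$y,y'$. Equivalently, the function $[y,z]\mapsto z-u(y)$ is monotone. By Rademacher's
theorem, over almost every $y$ this function has a gradient $\nu_u(y)\in\R^d$. It
satisfies $\nu_u\ge0$ and $\ell(\nu_u)=d$. The \emph{graph} of $u$ is the set of
points $[y,u(y)]$. The next lemma is the analogue of~\cite[Lemma~2.1]{MPT}.

\begin{lemma}\label{lem:ext}
Every finite nonempty antichain $\cA\subset\R^d$ lies on the graph of a height function.
\end{lemma}

\begin{proof}
Put $u(y):=\min\{z_0+\|y-y_0\|:[y_0,z_0]\in\cA\}$. This is a height function by the
triangle inequality. For $[y,z]\in\cA$ we have $u(y)\le z$, and strict inequality would
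give another point of $\cA$ below $[y,z]$.
\end{proof}

\subsection{Two functionals}
For an integrable $\rho\ge0$, define
\[
F^W(\rho):=\E\,W(\Pi_\rho),\qquad F^A(\rho):=\log\E A(\Pi_\rho).
\]
We treat them together, and write $F$ for either one.

\begin{lemma}\label{lem:F}
The following hold.
\begin{enumerate}
\item[(i)] $F(\rho)\le F(\rho+\rho')\le F(\rho)+F(\rho')$. The second inequality is an
equality if $\rho$ and $\rho'$ are carried by incomparable sets.
\item[(ii)] $F$ does not change when the measure $\rho\,dx$ is pushed forward by a
translation or by a positive diagonal matrix.
\item[(iii)] If $\rho$ is a product of functions of one coordinate each, then
$F(\rho)\le C\,(\int\rho)^\beta$.
\item[(iv)] $\Var W(\Pi_\rho)\le\E\,W(\Pi_\rho)$.
\item[(v)] Suppose that every finite antichain in $D$ lies in one of the sets
$D_1,\dots,D_k$. Then $F(\rho1_D)\le M+k\sqrt M+\log k$, where
$M:=\max_jF(\rho1_{D_j})$.
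\end{enumerate}
\end{lemma}

\begin{proof}
We have $W(X\cup X')\le W(X)+W(X')$ and $A(X\cup X')\le A(X)A(X')$, with equality for
incomparable sets. This gives~(i). The maps in~(ii) preserve the order.

For~(iii), apply the marginal distribution functions to reduce to constant intensity
$t$ on the unit cube. Since $2^W\le A$, by Jensen's inequality it is enough to bound
$F^A$. We always have $F^A(\rho)\le\int\rho$, which settles the case $t\le1$. For
$t>1$, cut the cube into $k^d$ equal cells indexed by $\{1,\dots,k\}^d$, where
$k=\lceil t^{1/d}\rceil$. Given an antichain, let $I$ be the order ideal generated by
the indices of the cells it meets. Each such index $a$ has $a\in I$ and
$a+\one\notin I$. There are at most $dk^m$ indices with this property, at most one on
each line parallel to~$\one$, and their cells have total intensity at most $dk^m$. Each
of the $k^{d-2}$ planar slices of $I$ is described by a lattice path, so there are at
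most $4^{k^m}$ ideals. Thus $F^A\le(d+\log4)\,k^m$.

For~(iv), the Poincar\'e inequality and the Mecke formula bound the variance by the
expected number of points whose removal lowers the width. Such points belong to every
largest antichain. Part~(v) is a union bound for $F^A$, and follows from~(iv)
for~$F^W$.
\end{proof}

\subsection{Linear extensions and monotone functions}\label{ss:mono}
Let $X\subset\R^d$ have $k$ points. The monotone maps $f:X\to[0,N]$ form the dilated
\emph{order polytope} of~$X$. It is the union of $L(X)$ congruent simplices, one for
each ordering of the values of $f$, and has volume $N^kL(X)/k!$, see~\cite{Sta}.

\begin{lemma}\label{lem:crude}
There is $C=C(d)$ such that for every fixed $v\ge1$, whp as $R\to\infty$, the monotone
maps $\Pi\cap(0,R)^d\to[0,vR]$ have volume at most $(Cv)^{R^d}$.
\end{lemma}

\begin{proof}
Let $X=\Pi\cap(0,R)^d$ and $k=|X|$. Removing minimal elements one at a time shows that
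$L(X)\le W(X)^k$, so the volume is at most $(\ee vR\,W(X)/k)^k$. Whp we have
$k=(1+o(1))R^d$, and $W(X)\le CR^m$ by Lemma~\ref{lem:F}(iii),(iv).
\end{proof}

Let $\cM$ be the set of monotone functions $h:(0,1)^d\to[0,1]$, with the $L^1$
distance. Monotone functions are differentiable almost everywhere~\cite{CC}. The space
$\cM$ is compact, since a sequence that converges at all rational points converges
almost everywhere to a monotone function. If $\|h'-h\|_1<\delta^{d+1}$, then
\begin{equation}\label{eq:sandwich}
h(x-\delta\one)-\delta\,\le\,h'(x)\,\le\,h(x+\delta\one)+\delta
\qquad\text{for } x\in(\delta,1-\delta)^d,
\end{equation}
as otherwise $|h'-h|>\delta$ on a cube of side~$\delta$.

\section{Variational principles for random orders}\label{s:vp}

\subsection{Antichains}
In the first principle the intensity plays the role of a position-dependent weight.
For a height function $u$, put
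\[
J_\rho(u)\,:=\,\int_\cH\rho\bigl([y,u(y)]\bigr)^\beta\,\sigma\bigl(\nu_u(y)\bigr)\,dy .
\]

\begin{theorem}[Weighted variational principle for antichains]\label{thm:vp1}
Let $F$ be $F^W$ or $F^A$. There is a constant $c\in(0,\infty)$, denoted $c^W_d$ or
$c^A_d$ respectively, such that for every continuous $\rho\ge0$ with $\rho/\gamma$
bounded,
\[
\lim_{t\to\infty}t^{-\beta}F(t\rho)\,=\,c\,\sup_uJ_\rho(u).
\]
\end{theorem}

By the AM--GM inequality we have $\sigma(\nu_u)\le1$, with equality for $u=0$. This
gives the following consequence, which is the form we use.

\begin{corollary}\label{cor:flat}
Let $\rho_*(y):=\sup_z\rho([y,z])$. The limit in Theorem~\ref{thm:vp1} is at most
$c\int_\cH\rho_*^\beta\,dy$, with equality if $\rho_*=\rho$ on~$\cH$.
\end{corollary}

\subsection{Linear extensions}
Let $X_N:=\Pi\cap(0,N)^d$. To a monotone map $f:X_N\to[0,N]$ we attach the function
\[
h_f(x):=N^{-1}\max\{f(x'):x'\in X_N,\ x'\le Nx\},
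\]
where an empty maximum is~$0$. Then $h_f\in\cM$, and $f(x)=Nh_f(x/N)$ on~$X_N$. For a
Borel set $\cU\subseteq\cM$, let $Z_N(\cU)$ be the volume of the set of monotone $f$
with $h_f\in\cU$. Define
\[
\Psi(h)\,:=\,\int_{(0,1)^d}\log\sigma(\nabla h)\,dx\ \in\ [-\infty,0].
\]
The integral makes sense because $\int\partial_ih\le1$ for each~$i$.

\begin{theorem}[Variational principle for linear extensions]\label{thm:vp2}
There is $s_d\in\R$ with the following properties as $N\to\infty$.
\begin{enumerate}
\item[(a)] If $h\in\cM$ and $b>s_d+\Psi(h)$, then $h$ has an open neighborhood $\cU$
such that whp $\log Z_N(\cU)\le bN^d$.
\item[(b)] If $h\in\cM$ is $C^1$ on the closed cube with positive partial derivatives,
and $b<s_d+\Psi(h)$, then whp $\log Z_N(\cM)\ge bN^d$.
\end{enumerate}
\end{theorem}

\section{From the variational principles to the limit theorems}\label{s:apply}

In \S\ref{ss:width} and \S\ref{ss:anti} we apply $\Phi^{-1}$ to every coordinate. This
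preserves the order, and turns $P_n$ into a sample from~$\gamma$. Since
\begin{equation}\label{eq:split}
\gamma([y,z])=\gamma(y)\,\ee^{-z^2/(2d)},
\end{equation}
Corollary~\ref{cor:flat} gives
\begin{equation}\label{eq:Id}
F(t\gamma)\sim c\,I_d\,t^\beta,\qquad\text{where}\quad
I_d:=\int_\cH\gamma^\beta\,dy=d^{-1/2}\beta^{-m/2}.
\end{equation}
Let $\mu$ be the probability measure $\gamma^\beta dy/I_d$ on~$\cH$. It is a centered
Gaussian measure, whose covariance matrix is $1/\beta$ times the orthogonal projection
onto~$\cH$. The diagonal entries of this matrix are $1$ and the others are $-1/m$. Thus
$\mu$ is the measure $\mu_d$ in the new coordinates.

\subsection{The width}\label{ss:width}
We can couple $P_n$ with Poisson processes so that whp
$\Pi_{t_-\gamma}\subseteq P_n\subseteq\Pi_{t_+\gamma}$, where $t_\pm=n\pm n^{2/3}$.
By~\eqref{eq:Id} and Lemma~\ref{lem:F}(iv), the ratio $W(P_n)/n^\beta$ converges in
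probability to
\begin{equation}\label{eq:omega}
\omega_d:=c^W_d\,I_d .
\end{equation}
This is the first limit in Theorem~\ref{thm:limits}.

\begin{proof}[Proof of Theorem~\ref{thm:shapes}(b)]
Let $D\subseteq\R^d$ be closed, let $\chi$ be continuous with $1_D\le\chi\le1$, and let
$\e>0$. By the same coupling and Corollary~\ref{cor:flat}, whp
\begin{equation}\label{eq:restricted}
\frac{W(P_n\cap D)}{W(P_n)}\,\le\,\frac1{I_d}\int_\cH(\gamma\chi)_*^\beta\,dy+\e .
\end{equation}
First let $D$ be the set of points over a closed set $E\subseteq\cH$, and let $\chi$
depend only on $y$ and decrease to~$1_D$. We find that whp every largest antichain has
at most a fraction $\mu(E)+\e$ of its points over~$E$. Apply this to the closure and to
the complement of a cube. It follows that the projection to $\cH$ of the uniform
measure on a largest antichain converges to $\mu$ in probability.

It remains to show that for every cube $B$ and $\delta>0$, whp no largest antichain
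contains a point $[y,z]$ with $y\in B$ and $|z|\ge\delta$. There are finitely many
small open balls $U\subset\R^d$, centered on $\cH$, such that each point of this kind
lies strictly above or strictly below all of some~$U$. An antichain through the point
then avoids~$U$. Take $D=\R^d\setminus U$, with $\chi<1$ on~$U$. By~\eqref{eq:split} we
have $(\gamma\chi)_*<\gamma$ on $U\cap\cH$. So the right side of~\eqref{eq:restricted}
is less than $1$ for small~$\e$, and whp no largest antichain avoids~$U$.
\end{proof}

\subsection{The probability of an antichain}\label{ss:anti}
Write $q_k=q_d(k)$ and $a:=c^A_dI_d$. By~\eqref{eq:EA} and~\eqref{eq:Id},
\begin{equation}\label{eq:G}
G(t):=\sum_{k\ge0}\frac{t^kq_k}{k!}=\exp\bigl((a+o(1))\,t^\beta\bigr).
\end{equation}
To pass from $G$ to each of its coefficients we need two simple estimates.

\begin{lemma}\label{lem:q}
For $j,k\ge1$ we have \ $q_{j+k}\ge q_jq_k\big/\binom{j+k}j$ \ and \
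$\log q_j\ge-\frac jm\log j-Cj$.
\end{lemma}

\begin{proof}
Among $j+k$ points, those with the $j$ smallest first coordinates also have the $j$
largest second coordinates with probability $1/\binom{j+k}j$. Given this event, they
are incomparable with the other $k$ points, and the two groups are independent random
orders. This proves the first bound.

For the second, cut the unit cube into $M^d$ equal open cells, where
$M=\lceil(dj)^{1/m}\rceil$. At least $M^m/d\ge j$ cells have the same sum of indices,
and these are pairwise incomparable. Placing one point in each of $j$ such cells gives
$q_j\ge j!\,M^{-dj}$.
\end{proof}

\begin{proof}[Proof of the third limit in Theorem~\ref{thm:limits}]
For $r>0$ define $t(r)$ by $\beta a\,t(r)^\beta=r$, and put
\begin{equation}\label{eq:alpha}
\alpha_d:=\ee^{1/m}\bigl(\beta\,c_d^A\,I_d\bigr)^{1/\beta}.
\end{equation}
By Stirling's formula, the claim $\log q_n=-\frac nm\log n+n\log\alpha_d+o(n)$ is
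equivalent to
\begin{equation}\label{eq:term}
t(n)^n\,q_n/n!\,=\,\exp\bigl(n/\beta+o(n)\bigr).
\end{equation}
The upper bound holds because the left side is a term of $G(t(n))$.

For the lower bound, fix a small $\e>0$ and let $t=t((1-\e)n)$. For $\delta,\theta>0$,
the terms of $G(t)$ with $k\ge(\beta a+\delta)t^\beta$ add up to at most
\[
\ee^{-\theta(\beta a+\delta)t^\beta}G(\ee^\theta t)
=\exp\bigl((a-\theta\delta+O(\theta^2)+o(1))\,t^\beta\bigr),
\]
which is $o(G(t))$ if $\theta$ is small. The terms with $k\le(\beta a-\delta)t^\beta$
are handled in the same way with~$-\theta$. Hence there is $k=(1-\e+o(1))n$ whose term
is $G(t)\ee^{-o(n)}$. For this $k$ we get
$\log q_k=-\frac km\log k+k\log\alpha_d+o(n)$. Now Lemma~\ref{lem:q} with $j=n-k$ gives
\[
\log q_n\,\ge\,-\tfrac nm\log n+n\log\alpha_d-C\e\log(1/\e)\,n-o(n),
\]
and we let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shapes}(c)]
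Let $E_n$ be the event that $P_n$ is an antichain. Let $g$ be bounded and continuous
with $\int g\,d\mu=0$, and put $\Sigma_n:=\sum_{x\in P_n}g(x)$. Keeping one term
of~\eqref{eq:EA}, we have
\[
\frac{t^nq_n}{n!}\;\E\bigl[\ee^{\theta\Sigma_n}\,\big|\,E_n\bigr]
\,\le\,\exp F^A\bigl(t\gamma\ee^{\theta g}\bigr).
\]
Take $t=t(n)$. By~\eqref{eq:term} and Corollary~\ref{cor:flat},
\[
\limsup_{n\to\infty}\frac1n\log\E\bigl[\ee^{\theta\Sigma_n}\,\big|\,E_n\bigr]
\le\frac1\beta\int\bigl(\ee^{\beta g_\theta}-1\bigr)\,d\mu,
\qquad g_\theta(y):=\sup_z\Bigl(\theta g([y,z])-\frac{z^2}{2d}\Bigr).
\]
As $\theta\to0$, the functions $g_\theta/\theta$ are uniformly bounded and converge
to~$g$ on $\cH$, since the supremum is attained at $z=O(|\theta|^{1/2})$. So the right
side is $o(\theta)$. By Markov's inequality, for every $\delta>0$ there is $c>0$ with
\begin{equation}\label{eq:expconc}
\PP\bigl(|\Sigma_n|>\delta n\,\big|\,E_n\bigr)\le\ee^{-cn}
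\end{equation}
for all large $n$, which proves the claim.
\end{proof}

\subsection{The number of linear extensions}
We return to the unit cube, and first solve the variational problem.

\begin{proposition}\label{prop:max}
We have $\Psi(h^*)=-\frac12\log d$. Every $h\in\cM$ which is not equal to $h^*$ almost
everywhere has $\Psi(h)<\Psi(h^*)$.
\end{proposition}

\begin{proof}
Substitute $x_i=\Phi(\xi_i)$, and write $\xi=\xi^\perp+S\one/\sqrt d$ with
$\xi^\perp\in\cH$. Under Lebesgue measure on the cube, $\xi$ is standard Gaussian, so
$S$ is standard normal and independent of~$\xi^\perp$. We have $h^*=\Phi(S)$ and
\[
\partial_ih^*=\frac{\varphi(S)}{\sqrt d\,\varphi(\xi_i)}\,.
\]
Since $S$ and $\xi_i$ have the same law, $\log\partial_ih^*$ is integrable with
integral $-\frac12\log d$.

Given $h\in\cM$, let $H(\xi):=h(x)$. The inequality $\log r\le r-1$ and the chain rule give
\[
\Psi(h)-\Psi(h^*)\,\le\,\int\frac1d\sum_{i=1}^d\frac{\partial_ih}{\partial_ih^*}\,dx-1
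\,=\,\E\,\frac{\partial_SH}{\varphi(S)}-1
\,=\,\E_{\xi^\perp}\!\int_\R\partial_SH\,dS-1\,\le\,0 .
\]
The last step holds because $H$ is nondecreasing in $S$ with values in $[0,1]$. In the
case of equality, $\nabla h=\nabla h^*$ almost everywhere. Then on almost every line
parallel to $\one$ we have $\partial_SH=\varphi(S)$ almost everywhere. Integrating from
$-\infty$ gives $H\ge\Phi(S)$, and integrating from $+\infty$ gives $H\le\Phi(S)$.
\end{proof}

\begin{proof}[Proof of the second limit in Theorem~\ref{thm:limits}]
Theorem~\ref{thm:vp2}(b) applies to the functions $h^*(\delta\one+(1-2\delta)x)$, and
their values of $\Psi$ tend to $\Psi(h^*)$ as $\delta\to0$. Theorem~\ref{thm:vp2}(a),
Proposition~\ref{prop:max} and the compactness of $\cM$ give the matching upper bound.
Hence
\begin{equation}\label{eq:ZN}
N^{-d}\log Z_N(\cM)\to s_d-\tfrac12\log d\qquad\text{in probability.}
\end{equation}
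Take $N^d=n+n^{2/3}$, and couple so that whp $P_n\subseteq X_N/N$ and
$k:=|X_N|\le n+2n^{2/3}$. Each linear extension of $P_n$ is induced by at least one and
at most $k^{k-n}=\ee^{o(n)}$ linear extensions of~$X_N$. Since
$Z_N(\cM)=N^kL(X_N)/k!$, Stirling's formula gives the claim with
\begin{equation}\label{eq:lambda}
\lambda_d:=\ee^{s_d-1}/\sqrt d .
\end{equation}
This completes the proof of Theorem~\ref{thm:limits}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shapes}(a)]
Keep the notation of the last proof, and let $K=[\delta,1-\delta]^d$.
By~\eqref{eq:sandwich} and the continuity of $h^*$, there is an open neighborhood $\cU$
of $h^*$ all of whose members are within $\delta/3$ of $h^*$ on~$K$. Cover the compact
set $\cM\setminus\cU$ using Theorem~\ref{thm:vp2}(a) and Proposition~\ref{prop:max}.
Comparing with~\eqref{eq:ZN}, we get $c>0$ such that whp
$Z_N(\cM\setminus\cU)\le\ee^{-2cn}Z_N(\cM)$.

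Given $X_N$, choose a monotone $f:X_N\to[0,N]$ uniformly. The ranking of its values is
a uniform linear extension $T$, and is independent of the set of values, which is a
uniform sample of size $k$ from $[0,N]$. With probability at least $\frac12$, for all
$j$ the $j$-th smallest value is within $\delta N/3$ of $jN/k$. Therefore at most
$2\ee^{-2cn}L(X_N)$ linear extensions of $X_N$ have $|T(x)/k-h^*(x/N)|>2\delta/3$ for
some $x\in X_N\cap NK$. Every linear extension of $P_n$ that violates~(a) is induced by
one of these, as ranks change by $o(n)$. Finally, $L(X_N)\le\ee^{o(n)}L(P_n)$.
\end{proof}

By~\eqref{eq:mean}, the growth constant of $\E L(P_n)$ is $\alpha_{d+1}/\ee$. The
typical value is exponentially smaller.

\begin{corollary}
For every $d\ge2$ we have $\lambda_d<\alpha_{d+1}/\ee$.
\end{corollary}

\begin{proof}
The first $d$ coordinates are not independent under $\mu_{d+1}$. So there is a
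continuous function $g$ of these coordinates with mean $0$ under $\mu_{d+1}$ and mean
$1$ under Lebesgue measure. The event $\sum_{x\in P_n}g(x)>n/2$ holds whp.
By~\eqref{eq:expconc} in dimension $d+1$ and the argument for~\eqref{eq:mean}, it
contributes at most a fraction $\ee^{-cn}$ of $\E L(P_n)$. Now apply Markov's inequality.
\end{proof}

\section{Proofs of the variational principles}\label{s:proof}

Both proofs have two steps. We first treat configurations close to a plane. We then
cut an arbitrary configuration into small cells, in most of which it is nearly planar.

\subsection{Antichains near a hyperplane}
For a cube $B\subset\cH$, a number $\tau>0$ and a vector $\nu\ge0$ with $\ell(\nu)=d$,
define the \emph{slab}
\[
S_\nu(B,\tau):=\{x\text{ over }B:\ |\nu\cdot x|\le\tau\}.
\]
It is a parallelepiped of volume $2\tau|B|$. Let $f_\nu(R,\tau)$ be the value of $F$ on
its indicator function when $B$ has side~$R$. By Lemma~\ref{lem:F}(ii), the position of
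$B$ does not matter.

\begin{lemma}\label{lem:slab}
The constant
\begin{equation}\label{eq:c}
c\,:=\,\sup_{\tau>0}\ \lim_{R\to\infty}R^{-m}f_\one(R,\tau)
\end{equation}
is well defined, positive and finite. For all $\nu$ and $B$, the lower and upper limits
of
\[
t^{-\beta}F\bigl(t\,1_{S_\nu(B,\e)}\bigr)\qquad\text{as }t\to\infty
\]
both tend to $c\,\sigma(\nu)|B|$ as $\e\to0$.
\end{lemma}

\begin{proof}
\emph{Case 1: all $\nu_i>0$.} Put $K=2/\min_i\nu_i$. Comparable points with
$|\nu\cdot x|\le\tau$ are at $\ell^1$-distance at most $K\tau$. So slabs over cubes that
are separated by a gap of $K\tau$ are incomparable. Packing and covering,
Lemma~\ref{lem:F}(i) gives
\[
\Bigl\lfloor\frac{R'}{R+K\tau}\Bigr\rfloor^mf_\nu(R,\tau)\,\le\,f_\nu(R',\tau)
\,\le\,\Bigl\lceil\frac{R'}R\Bigr\rceil^mf_\nu(R,\tau).
\]
Hence $c_\nu(\tau):=\lim_RR^{-m}f_\nu(R,\tau)$ exists, and for all $R$,
\begin{equation}\label{eq:two}
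c_\nu(\tau)\,R^m\,\le\,f_\nu(R,\tau)\,\le\,c_\nu(\tau)\,(R+K\tau)^m .
\end{equation}
The function $c_\nu(\tau)$ is nondecreasing. It is positive because $f_\nu>0$, and it is
bounded by~\eqref{eq:two} with $R=\tau$ and Lemma~\ref{lem:F}(iii). Let $c_\nu$ be its
supremum. If $B$ has side $r$, then
$F(t1_{S_\nu(B,\e)})=f_\nu(rt^{1/d},\e t^{1/d})$. So by~\eqref{eq:two} both limits in
the lemma lie between $c_\nu r^m$ and $c_\nu(r+K\e)^m$.

It remains to show that $c_\nu=\sigma c_\one$, where $\sigma=\sigma(\nu)$. The map
$x_i\mapsto\nu_ix_i/\sigma$ has determinant one, and takes the layer
$|\nu\cdot x|\le\tau$ to the layer $|\ell(x)|\le\tau/\sigma$. Tile the second layer by
slabs over cubes of side~$R_0$. Comparing volumes, we see that the image of a slab over
a cube of side $R\to\infty$ meets $(\sigma+o(1))(R/R_0)^m$ tiles. Subadditivity and
$R_0\to\infty$ give $c_\nu(\tau)\le\sigma c_\one(\tau/\sigma)$. The inverse map gives
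the reverse inequality.

\emph{Case 2: some $\nu_i=0$.} The slab $S_\nu(B,\e)$ is covered by $O(\e^{2-d})$ boxes
of bounded length in direction $i$ and of length $\e$ in the other directions. By
Lemma~\ref{lem:F}(i),(iii), the upper limit is
$O(\e^{2-d+m\beta})=O(\e^{1/d})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vp1}}
For a Borel set $D$, let $\underline F(D)$ and $\overline F(D)$ be the lower and upper
limits of $t^{-\beta}F(t\rho1_D)$. Fix a cube $B\subset\cH$ and a height function~$u$.
Cut $B$ into $k^m$ equal cubes, and let $Q=Q_k(y)$ be the one containing~$y$. For almost
every $y\in B$, this cube is defined for all $k$ and $u$ is differentiable at~$y$. For
such $y$, put $x_0=[y,u(y)]$ and $\nu=\nu_u(y)$. Then, as $k\to\infty$,
\begin{equation}\label{eq:tangent}
z'-u(y')=\nu\cdot(x'-x_0)+o(1/k)\qquad\text{uniformly for } x'=[y',z']
\text{ over }\overline Q .
\end{equation}

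\smallskip
\emph{Lower bound.} Let $D(Q)$ be the set of points $x$ over $Q$ with the following
property: every $x'\ge x$ over $\partial Q$ is strictly above the graph of~$u$, and
every $x'\le x$ over $\partial Q$ is strictly below it. The sets $D(Q)$ for different
cubes are incomparable. Indeed, an increasing segment from $D(Q)$ to $D(Q')$ would pass
over $\partial Q$ strictly above the graph, and then over $\partial Q'$ strictly below
it. This is impossible, as $z-u(y)$ is monotone. By Lemma~\ref{lem:F}(i),
\[
\underline F(\R^d)\ge\int_Bg_k\,dy,\qquad\text{where}\quad
g_k(y):=\underline F(D(Q))/|Q| .
\]
Suppose that all $\nu_i>0$. Fix $\theta<1$, and let $Q^-$ be $Q$ shrunk by the factor
$\theta$ about its center. If $x$ over $Q^-$ and $x'$ over $\partial Q$ are comparable,
then $|\nu\cdot(x'-x)|\ge c'/k$, where $c'>0$ does not depend on~$k$. So
by~\eqref{eq:tangent}, for $\e<c'/2$ and large $k$, the set $D(Q)$ contains all $x$ over
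$Q^-$ with $|\nu\cdot(x-x_0)|\le\e/k$. These points form a translate of
$k^{-1}S_\nu(\theta B,\e)$, on which $\rho=\rho(x_0)+o(1)$. By Lemma~\ref{lem:slab} and
scaling, letting $\e\to0$ and then $\theta\to1$, we get
\[
\liminf_k g_k(y)\ge c\,\rho(x_0)^\beta\sigma(\nu).
\]
This bound is trivial if some $\nu_i=0$. Fatou's lemma and $B\uparrow\cH$ now give
$\underline F(\R^d)\ge cJ_\rho(u)$.

\smallskip
\emph{Upper bound.} Let $D_k(u)$ be the set of points $[y,z]$ over $B$ with
$|z-u(y)|<k^{-2}$, and let $D_k(u,Q)$ be its part over~$Q$. By subadditivity,
\[
\overline F(D_k(u))\le\int_B\tilde g_k\,dy,\qquad\text{where}\quad
\tilde g_k(y):=\overline F(D_k(u,Q))/|Q| .
\]
The set $D_k(u,Q)$ has diameter $O(1/k)$, so the functions $\tilde g_k$ are uniformly
bounded by Lemma~\ref{lem:F}(iii). By~\eqref{eq:tangent}, for every $\e>0$ and large $k$
this set lies in a translate of $k^{-1}S_\nu(B,\e)$. Thus
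$\limsup_k\tilde g_k(y)\le c\rho(x_0)^\beta\sigma(\nu)$ by Lemma~\ref{lem:slab}. Given
$\eta>0$, Fatou's lemma provides $k=k(u)$ with
\begin{equation}\label{eq:nbhd}
\overline F(D_k(u))\le cJ_\rho(u)+\eta .
\end{equation}

The complement of $K=[-r,r]^d$ is a union of $2d$ half-spaces, and the restriction of
$\gamma$ to each of them is a product function. By Lemma~\ref{lem:F}(i),(iii) we have
$\overline F(\R^d\setminus K)\le\eta$ for large~$r$. Choose $B$ so that $K$ lies
over~$B$. By the Arzel\`a--Ascoli theorem, the height functions whose graphs meet $K$
form a compact set for uniform convergence on~$B$. So by Lemma~\ref{lem:ext}, there are
finitely many sets $D_{k(u)}(u)$ such that every finite antichain in $K$ lies in one of
them. Lemma~\ref{lem:F}(v) and~\eqref{eq:nbhd} give
$\overline F(\R^d)\le c\sup_uJ_\rho(u)+2\eta$. \qed

\subsection{Monotone functions near a linear function}\label{ss:pinned}
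Let $Q$ be a box and let $h$ be continuous and monotone on~$\overline Q$. Call
$f:\Pi\cap Q\to\R$ \emph{admissible} if the function equal to $f$ on $\Pi\cap Q$ and to
$h$ on $\partial Q$ is monotone. Let $Z(Q,h)$ be the volume of the set of admissible
$f$, with $Z=1$ if $\Pi\cap Q$ is empty. We record three properties.

First, if $Q$ is cut into boxes $Q_j$, then almost surely
\begin{equation}\label{eq:super}
Z(Q,h)\ge\prod_jZ(Q_j,h).
\end{equation}
Indeed, choose an admissible function in each box. An increasing segment from
$x\in Q_i$ to $x'\in Q_j$, with $i\ne j$, leaves $Q_i$ at a point $w$ and enters $Q_j$
at a point $w'\ge w$. So $f(x)\le h(w)\le h(w')\le f(x')$. The same argument applies
when $x$ or $x'$ is on~$\partial Q$.

Second, the translation $f\mapsto f+h-h'$ shows that
\begin{equation}\label{eq:add}
Z(Q,h)\ge Z(Q,h')\qquad\text{if $h-h'$ is monotone.}
\end{equation}

Third, for $x\in\Pi\cap Q$, let $r_0(x)$ be the $\ell^1$-distance from $x$ to the
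nearest other point of $\Pi$ comparable with~$x$. Let $r_Q(x)$ be the minimum of
$r_0(x)$ and $\operatorname{dist}(x,\partial Q)$. If $|\zeta(x)|\le r_Q(x)/2$ for
all~$x$, then $\ell+\zeta$ is admissible for $h=\ell$. Hence
\begin{equation}\label{eq:room}
Z(Q,\ell)\ge\prod_{x\in\Pi\cap Q}r_Q(x).
\end{equation}
For a point added to $\Pi$ at a fixed location, we have
\begin{equation}\label{eq:r0}
\PP(r_0>r)=\exp(-2r^d/d!),
\end{equation}
so $\log r_0$ is integrable. Admissible functions take values in the bounded interval
$\ell(\overline Q)$. Together with~\eqref{eq:room} and the Mecke formula, this shows
that $\E|\log Z(Q,\ell)|$ is finite, and bounded when the side lengths of $Q$ stay in a
compact subset of $(0,\infty)$.

\begin{lemma}\label{lem:pinned}
The constant $s_d:=\sup_Q\,\E\log Z(Q,\ell)/|Q|$ is finite. For every box $Q$ and every
$p\in(0,\infty)^d$, as $R\to\infty$,
\[
\frac{\log Z(RQ,\,p\cdot x)}{|RQ|}\ \to\ s_d+\log\sigma(p)\qquad\text{in probability.}
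\]
\end{lemma}

\begin{proof}
First let $p=\one$, and call the left side $Y_R$. Fix a box $Q_0$. Cut $RQ$ into
translates of $Q_0$ and $O(R^m)$ further boxes whose sides are between one and two times
those of~$Q_0$. By~\eqref{eq:super} and the law of large numbers,
\[
Y_R\ \ge\ \E\log Z(Q_0,\ell)/|Q_0|-\eta_R,\qquad\text{where }\ \E|\eta_R|\to0 .
\]
When $Q$ is the unit cube, $Y_R\le C$ whp by Lemma~\ref{lem:crude}. So $s_d$ is finite.
Since $Q_0$ is arbitrary, the negative part of $Y_R-s_d$ tends to $0$ in~$L^1$. But
$\E Y_R\le s_d$, so $Y_R\to s_d$ in~$L^1$.

For general $p$, put $\sigma=\sigma(p)$. The map $x_i\mapsto p_ix_i/\sigma$ preserves the
order, the volume and the law of $\Pi$. It takes boxes to boxes, and turns $p\cdot x$
into~$\sigma\ell$. Finally, $Z(Q,\sigma\ell)=\sigma^{|\Pi\cap Q|}Z(Q,\ell)$.
\end{proof}

Next we relax the boundary condition. For $p\ge0$, let $Z^\e_R(p)$ be the volume of the
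set of monotone $f:\Pi\cap(0,R)^d\to\R$ with $|f(x)-p\cdot x|\le\e R$ for all~$x$.

\begin{lemma}\label{lem:soft}
Let $p\ge0$ and $b>s_d+\log\sigma(p)$, where $\log0=-\infty$. Then there is $\e>0$ such
that whp $\log Z_R^\e(p)\le bR^d$.
\end{lemma}

\begin{proof}
Adding $\kappa\ell$ to $f$ shows that $Z_R^\e(p)\le Z_R^\e(p+\kappa\one)$ for $\kappa>0$.
So we may assume that all $p_i>0$. Choose $\kappa\in(0,1)$ with
$b>s_d+\log\sigma(p+\kappa\one)$. Put
\[
\theta=\e/\min_ip_i,\qquad Q=(0,R)^d,\qquad Q^+=(-\theta R,\,R+\theta R)^d .
\]
Let $f$ be counted by $Z^\e_R(p)$, and set it equal to $p\cdot x$ on~$\partial Q^+$. By
the choice of $\theta$ it is still monotone. Extend it to a monotone function $\bar f$
on $\overline{Q^+}$, by letting $\bar f(x)$ be the supremum of its values at points
$x'\le x$.

Let $\zeta$ vanish on $\Pi\cap Q$ and satisfy $|\zeta|\le r_{Q^+}/2$ on
$\Pi\cap(Q^+\setminus Q)$. Then $\bar f+\kappa(\ell+\zeta)$ is admissible in $Q^+$ for
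the function $(p+\kappa\one)\cdot x$. By Fubini's theorem,
\begin{equation}\label{eq:fill}
Z^\e_R(p)\prod_{x\in\Pi\cap(Q^+\setminus Q)}\kappa\,r_{Q^+}(x)
\ \le\ Z\bigl(Q^+,(p+\kappa\one)\cdot x\bigr).
\end{equation}
To bound the product, use
\[
-\log r_{Q^+}(x)\le\log^+\frac1{r_0(x)}+\log^+\frac1{\operatorname{dist}(x,\partial Q^+)}\,.
\]
The sums of the first term over unit lattice cubes are integrable, identically
distributed and have a finite range of dependence. So by the law of large numbers their
total is whp at most $C|Q^+\setminus Q|$. The sum of the second term has mean $O(R^m)$.
Now~\eqref{eq:fill} and Lemma~\ref{lem:pinned} give, whp,
\[
R^{-d}\log Z^\e_R(p)\le(1+2\theta)^d\bigl(s_d+\log\sigma(p+\kappa\one)\bigr)
+\bigl((1+2\theta)^d-1\bigr)\bigl(C+\log\tfrac1\kappa\bigr)+o(1).
\]
The right side is less than $b$ when $\e$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vp2}}
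Cut the unit cube into $k^d$ cubes $Q$ of side $1/k$.

For~(b), let $p_Q$ be the coordinatewise minimum of $\nabla h$ on~$\overline Q$.
By~\eqref{eq:super} and~\eqref{eq:add},
\[
Z_N(\cM)\ \ge\ Z\bigl((0,N)^d,\,Nh(\cdot/N)\bigr)\ \ge\ \prod_QZ(NQ,\,p_Q\cdot x).
\]
By Lemma~\ref{lem:pinned}, the logarithm of the right side divided by $N^d$ converges in
probability to $s_d+k^{-d}\sum_Q\log\sigma(p_Q)$. This tends to $s_d+\Psi(h)$ as
$k\to\infty$.

For~(a), put $\delta=k^{-2}$ and let $\cU_k$ be the open ball of radius $\delta^{d+1}$
around~$h$. Call $Q$ \emph{inner} if it is at distance at least $2/k$ from the boundary
of the unit cube. Let $Z_N^Q$ be the volume of the set of monotone
$f:\Pi\cap NQ\to[0,N]$ which, if $Q$ is inner, also satisfy
\begin{equation}\label{eq:cell}
h(x/N-\delta\one)-\delta\,\le\,f(x)/N\,\le\,h(x/N+\delta\one)+\delta .
\end{equation}
By~\eqref{eq:sandwich} we have $Z_N(\cU_k)\le\prod_QZ_N^Q$. Let $g_k$ be the step
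function whose value on $Q$ is the infimum of all $b'$ such that whp
$\log Z_N^Q\le b'|NQ|$. It suffices to prove that
\begin{equation}\label{eq:goal}
\limsup_{k\to\infty}\int g_k\,dx\ \le\ s_d+\Psi(h).
\end{equation}

For an inner cube with lowest corner $a$, put
\[
v_Q:=k\bigl(h(a+2\one/k)-h(a-\one/k)\bigr)+2 ,
\]
and put $v_Q:=k$ for the other $O(k^m)$ cubes. The functions counted by $Z_N^Q$ take
values in a fixed interval of length $v_QN/k$. So $\ee^{g_k}\le Cv_Q$ on $Q$, by
Lemma~\ref{lem:crude}. The cubes lie along at most $dk^m$ lines parallel to $\one$, and
telescoping along each line gives $\sum_Qv_Q\le Ck^d$. Thus $\int\ee^{g_k}\le C$, and
the positive parts of the $g_k$ are uniformly integrable.

Let $x$ be a point of differentiability of $h$ with irrational coordinates, and let
$p=\nabla h(x)$. For every $\e>0$ and all large $k$, the cube $Q\ni x$ is inner,
and~\eqref{eq:cell} forces $f$ to lie within $\e N/k$ of a fixed affine function with
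gradient~$p$. By Lemma~\ref{lem:soft} with $R=N/k$,
\[
\limsup_{k\to\infty}g_k(x)\le s_d+\log\sigma(\nabla h(x)).
\]
By uniform integrability we may apply Fatou's lemma, which gives~\eqref{eq:goal}. \qed

\section{The constants in high dimension}\label{s:high}

We have $I_d\sim\sqrt{\ee/d}$. So by~\eqref{eq:omega}, \eqref{eq:alpha}
and~\eqref{eq:lambda}, Theorem~\ref{thm:high} follows from the two propositions below.
The upper bound in the first one adapts two classical tools. These are averaging over
chains to count comparable pairs (cf.~\cite{Kle}), and the Kleitman--Winston method for
counting independent sets~\cite{KW}.

\begin{proposition}\label{prop:c}
As $d\to\infty$, we have $c_d^W\sim c_d^A\sim d/\ee$.
\end{proposition}

\begin{proof}
We use~\eqref{eq:c}. Fix $\e\in(0,\frac12)$, and let $S=S_\one(B,\tau)$, where $B$ has
side~$R$.

\smallskip
\emph{Lower bound.} Take $2\tau=(1-\e)d/\ee$. The points of $S$ comparable with a given
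point of $S$ have volume at most $\kappa:=(2\tau)^d/d!\le(1-\e)^d$. The points of
$\Pi\cap S$ that are comparable with no other form an antichain, so
$F^W(1_S)\ge|S|\ee^{-\kappa}$. By~\eqref{eq:EA},
\[
\E A(\Pi\cap S)\ \ge\ \sum_{k\ge0}\frac1{k!}\prod_{j=0}^{k-1}\bigl(|S|-j\kappa\bigr)_+
\ \ge\ (1+\kappa)^{\lfloor|S|/\kappa\rfloor}.
\]
Since $|S|=2\tau R^m$, and $\kappa\to0$ as $d\to\infty$, both constants are at least
$(1-\e-o(1))\,d/\ee$.

\smallskip
\emph{Comparable pairs.} Now fix $d$ and an arbitrary $\tau$, and put $a:=(1+\e)R^m$. For
a nonzero $v\ge0$, the projection to $\cH$ along $v$ moves points of $S$ by at most
$\tau$ in the $\ell^1$ norm. So for large $R$, the image of $S$ has measure at most $a$
for every such~$v$. Let $D\subseteq S$ be a Borel set. The points $x\in D$ such that
$x+jv\notin D$ for all $j\ge1$ are distinct modulo $\mathbb Zv$, so they have volume at
most $a\,\ell(v)$. Hence
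\[
\sum_{j\ge1}|D\cap(D-jv)|\ \ge\ |D|-a\,\ell(v).
\]
Integrate over all $v\ge0$ with $\ell(v)\le|D|/a$. If $\Gamma(D)$ denotes the measure of
the set of pairs $x\le x'$ in $D$, we obtain
\begin{equation}\label{eq:pairs}
\Gamma(D)\sum_{j\ge1}j^{-d}\ \ge\ |D|\,\Delta(|D|),\qquad\text{where}\quad
\Delta(V):=\frac{(V/a)^d}{(d+1)!}\,.
\end{equation}
Put $V_0:=(1+\e)\,a\,d/\ee$. Cut $S$ into congruent cells of small diameter and of
volume~$\delta$. Call two cells \emph{adjacent} if one lies entirely below the other.
The comparable pairs that do not lie in adjacent cells have measure tending to $0$ with
the diameter. Each pair is counted from both of its ends, and $\sum_jj^{-d}<2$.
So~\eqref{eq:pairs} has the following consequence for fine enough cells. Every union
$D$ of cells with $|D|\ge V_0$ contains a cell whose neighbors in $D$ have total volume
at least $\Delta(|D|)$.

\smallskip
\emph{Upper bound.} Let $Y(D)$ be either $\E A(\Pi\cap D)$ or
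$\E\exp(\e W(\Pi\cap D))$, and let $b=1$ or $b=\ee^\e-1$ accordingly. In both cases
$Y(D)\le\ee^{b|D|}$. Define
\[
g(V):=2\,\Delta\bigl(\max\{V,V_0\}\bigr)^{-2/3},\qquad
\Lambda(V):=bV_0+\int_0^Vg .
\]
We claim that $\log Y(D)\le\Lambda(|D|)$ for every union $D$ of cells. This is clear when
$|D|\le V_0$, and we proceed by induction on the number of cells. Let $V=|D|>V_0$, and
take a cell as above. Let $D'$ be $D$ without this cell, and let $D''$ be $D'$ without
its neighbors. An antichain either avoids the cell or avoids all its neighbors. The
number $k$ of points in the cell is independent of $\Pi\cap D''$, and for small $\delta$
both $\E[2^k-1]$ and $\E[\ee^{\e k};\,k\ge1]$ are at most~$2\delta$. Thus
\[
Y(D)\le Y(D')+2\delta\,Y(D'').
\]
Write $g=g(V)$ and $\Delta=\Delta(V)$. The function $g(\cdot)$ is nonincreasing, and
$\ee^{-x}\le x^{-2}$ for $x>0$. So for small $\delta$, the induction hypothesis gives
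\[
Y(D)\,\ee^{-\Lambda(V)}\,\le\,\ee^{-\delta g}+2\delta\,\ee^{-g\Delta}
\,\le\,1-\frac{\delta g}2+\frac{2\delta}{(g\Delta)^2}\,=\,1-\frac{\delta g}4\,\le\,1 .
\]
This proves the claim.

Put $g_0:=g(V_0)$. Then $\int_0^\infty g\le4g_0V_0$, so $\log Y(S)\le(b+4g_0)V_0$. The
number $g_0$ depends only on $d$ and~$\e$, and by Stirling's formula it tends to $0$ as
$d\to\infty$. Using Jensen's inequality for the width, we conclude that
\[
c_d^A\le(1+\e)^2(1+4g_0)\,\frac d\ee\,,\qquad
c_d^W\le(1+\e)^2\,\frac{\ee^\e-1+4g_0}\e\cdot\frac d\ee\,.
\]
Let $d\to\infty$ and then $\e\to0$.
\end{proof}

\begin{proposition}
As $d\to\infty$, we have $\ee^{s_d}\sim d/\ee$.
\end{proposition}

\begin{proof}
Let $Q=(0,R)^d$ with $R\to\infty$. By~\eqref{eq:room}, \eqref{eq:r0} and the Mecke formula,
\[
s_d\ \ge\ \E\log r_0\ =\ \tfrac1d\bigl(\log d!+O(1)\bigr)\ =\ \log(d/\ee)+o(1).
\]

For the upper bound, let $f$ be admissible in $Q$ for~$\ell$. For almost every such $f$,
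the points $(x,-f(x))$ form an antichain in~$\R^{d+1}$. The coordinate sum
$z=\ell(x)-f(x)$ of such a point satisfies $-\min_i(R-x_i)\le z\le\min_ix_i$. Hence
$x-\frac z{d+1}\one\in Q$. So the antichain lies in $RD$, where $D\subset\R^{d+1}$ is a
fixed bounded set over a cube of measure~$1$. For $\kappa>0$, condition on the number of
points of $\Pi$ in $Q$ and compare with~\eqref{eq:EA}. We get
\[
\E\,Z(Q,\kappa\ell)\ \le\ \exp\bigl(-R^d+F^A(\kappa1_{RD})\bigr),
\]
where $F^A$ is taken in dimension $d+1$. Apply Corollary~\ref{cor:flat} in that dimension
to continuous compactly supported majorants of~$1_D$. With Markov's inequality and
Lemma~\ref{lem:pinned}, this gives
\[
s_d+\log\kappa\ \le\ c_{d+1}^A\,\kappa^{d/(d+1)}-1 .
\]
Choosing $\kappa$ so that the right side vanishes, we get
$\ee^{s_d}\le(c_{d+1}^A)^{1+1/d}$. By Proposition~\ref{prop:c}, this is
$(1+o(1))\,d/\ee$.
\end{proof}

\section{Final remarks and open problems}\label{s:fin}

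\subsection{}
The only constants in Theorem~\ref{thm:limits} whose values we know are $\omega_2=2$
and $\alpha_2=\ee$. Let $P$ be a planar set of $n$ points with distinct coordinates,
and let $P'$ be its reflection in an axis. Then $L(P)L(P')\ge n!$ by Sidorenko's
inequality~\cite{Sid}, and $L(P)L(P')\le n!\,(\pi/2+o(1))^n$ by~\cite{BBS}. Hence
\[
\ee^{-1/2}\,\le\,\lambda_2\,\le\,\sqrt{\pi/(2\ee)}\,.
\]
Can $\lambda_2$ or $\alpha_3$ be found exactly?

\subsection{}
For $d=2$ and $F=F^W$, Theorem~\ref{thm:vp1} is a form of the variational principle of
Deuschel and Zeitouni~\cite{DZ} for longest monotone subsequences. Its extension to
chains in higher dimension is in~\cite{CEH}. For $d\ge3$ a largest antichain is a random
hypersurface, and the problem is closer in spirit to that of minimal cutsets in first
passage percolation~\cite{CT}.

\subsection{}
Statisticians know the function~\eqref{eq:hstar} as Stouffer's rule for combining
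$p$-values. Theorem~\ref{thm:shapes}(a) gives it a combinatorial meaning. Suppose that
$d$ judges rank $n$ candidates independently at random. Then nearly every overall
ranking that respects their unanimous preferences is close to the one produced by this
rule.

\subsection{}
In Corollary~\ref{cor:weak}, the identity, $\pi$, $\pi'$ and the longest permutation
arise in the limit by projecting a planar Gaussian cloud to four directions, spaced
$60$ degrees apart. We expect that a random multichain of any fixed length in the weak
order is described in the same way by equally spaced directions. For maximal chains,
Dauvergne~\cite{Dau} proved such a description with the Archimedean measure in place of
the Gaussian one. We do not know what happens between these two regimes.

\subsection{}
Our arguments give no rate of convergence. For $d=2$ the width has fluctuations of
order $n^{1/6}$, see~\cite{Rom}. For $d\ge3$ we do not know the correct order.

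\end{document}
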